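\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
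\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}

\title[Exponential mixing for the damped NLS]{Exponential mixing for the weakly damped cubic Schr\"odinger equation under degenerate Brownian forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove exponential mixing in $H^1$ for the one-dimensional defocusing cubic Schr\"odinger equation with arbitrarily weak linear damping and white-in-time forcing on finitely many Fourier modes. Two complex modes suffice, with periodic or Dirichlet boundary conditions. The published rates for this equation are polynomial, even when many modes are forced.

The obstacle is that rare excursions to large amplitude may amplify a small separation faster than the damping removes it. We compensate the separation during these excursions. This rests on a Malliavin observability estimate whose cost at frequency $N$ is $\exp(CN\log M)$, where $M$ measures the analyticity of the background solution. Combined with the $H^2$ conservation law, it gives a superlinear repair $r\mapsto r^{1+a}$ in time $\log(1/r)$, which fails with probability at most a power of $r$.
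\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time statistics of the cubic Schr\"odinger equation with weak damping and a random force. On $\T=\R/2\pi\Z$ the equation is
\begin{align}\label{eq:nls}
 \dd u=\bigl(iu_{xx}-i|u|^2u-\gamma u\bigr)\dd t+\sum_{j=1}^m b_j\dd W_t^j .
\end{align}
The unknown $u$ is complex valued and the damping $\gamma>0$ is arbitrary. The $W^j$ are independent real Brownian motions and the $b_j$ are trigonometric polynomials. Odd solutions correspond to the Dirichlet problem on $(0,\pi)$.

Equation \eqref{eq:nls} is a basic model of a dispersive medium that is driven at large scales and loses energy by friction. One wants to know how fast such a medium forgets its initial state. For viscous fluids the rate is exponential \cite{HM08,KS}, and the proofs use the strong dissipation of high frequencies. Here all frequencies are damped at the same rate, and nothing is smoothed in finite time.

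Debussche and Odasso \cite{DO} proved in 2005 that the one-dimensional cubic equation has a unique invariant measure when sufficiently many modes are forced. They obtained polynomial convergence of every order. Their paper treats the focusing sign; Guo and Liu \cite{GL} obtained polynomial rates for other powers and for both signs. Large damping is considered in \cite{BFZ}. For highly degenerate Brownian forcing, Liu, Lu and Shi \cite{LLS} recently proved polynomial mixing in three dimensions. Exponential rates are known when the noise is \emph{bounded} \cite{CXZZ,CXZ}, even if it acts on two modes only \cite{CXZ}. They are also known for damped wave equations with Brownian forcing \cite{Mar,LL}. To our knowledge, it has remained open since \cite{DO} whether the weakly damped Schr\"odinger equation with Brownian forcing on finitely many modes mixes exponentially. We answer this question for \eqref{eq:nls}.

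\medskip
\noindent\textbf{Main Theorem.}
{\it Suppose that the real span of the $b_j$ contains $\C\oplus\C e^{ix}$ in the periodic case, or $\C\sin x\oplus\C\sin2x$ in the Dirichlet case. Then, for every $\gamma>0$, equation \eqref{eq:nls} has a unique invariant measure on $H^1$, and the law of every $H^1$ solution converges to it exponentially fast in the Wasserstein distance of $1\wedge\|\cdot\|_{H^1}$.}
\medskip

Theorem~\ref{thm:main} gives the precise statement. The difficulty comes from the unboundedness of the noise. Two solutions separate at a rate of order $\|u\|_{L^\infty}^2$. The best a priori bound at our disposal is
\begin{align}\label{eq:intro-rate}
 \|u\|_{L^\infty}^2\le CY^{6/5},
\end{align}
where the amplitude $Y$, defined in \eqref{eq:Y}, has exponential tails. Suppose that a coupling has run for time $T$. Since high frequencies decay at rate $\gamma$, the separation is then still of size $e^{-CT}$ in general. As far as \eqref{eq:intro-rate} can tell, an excursion with $Y\approx T^{5/6}$ may undo this gain, and such excursions are much more likely than $e^{-cT}$. An exponential rate requires a coupling that survives all excursions with $Y\lesssim T$.

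\subsection{Superlinear repair over a growing time}
Our starting point is the method of Lin, Liu and Lu \cite{LLL} for the primitive equations. They estimate the cost of cancelling a perturbation by a shift of the noise, as a function of the frequency. They then let the number of cancelled modes depend on the incoming distance $r$, and obtain a repair $r\mapsto r^{1+a}$. Their repair takes a fixed time and acts on a compact set of regular states. It needs parabolic dissipation, and they point out that their argument does not apply to the Schr\"odinger equation.

We keep the dependence on $r$ but use it for another purpose. The repair now takes the time $T=\log(1/r)$, and it acts at all amplitudes $Y\lesssim T$. We cut this time into windows of length a negative power of $T$. At the end of each window the frequencies below
\begin{align*}
 N=\lceil T^{9/10}\rceil
\end{align*}
are removed from the separation. What remains follows, up to small errors, the linearized equation projected on the frequencies above $N$. We show that this equation loses at most a factor $\exp(CT^{9/10})$ against pure damping, outside an event of probability $e^{-cT}$. The proof uses the Hessian of the Hamiltonian as an energy, as in \cite{Gh,DO}, together with the $H^2$ conservation law of the integrable equation \cite{ZS,KT}. The separation thus drops from $r$ to $r^{1+a}$, except with probability $r^\varkappa$. A renewal argument of a standard kind \cite{DO,KS,LLS} turns this into exponential mixing.

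\subsection{A quantitative H\"ormander analysis at large amplitude}
A shift of the noise is affordable if it is smaller than a power of $r$. So the cost of removing $N$ modes must be $e^{o(T)}$. The low-mode observation cost in \cite{LLL} is $e^{CN^2}$, which is too large for our value of $N$. We prove the bound
\begin{align}\label{eq:intro-cost}
 \exp(CN\log M)
\end{align}
for backgrounds of analytic norm at most $M$ and analyticity radius $1/M$.

As in \cite{LLL}, which builds on \cite{MP,HM06,HM11}, a mode of frequency $N$ is written with brackets of length $O(N)$, and these brackets are read from one stochastic Taylor expansion of degree $O(N)$. Related bracket computations for the Schr\"odinger equation appear in \cite{Sa,CXZ}. Two changes lead to \eqref{eq:intro-cost}. We take a net over adjoint states, whose effective dimension is polynomial in $M$, instead of a net over the exponentially many signature coefficients. We also use the Carbery--Wright inequality \cite{CW}, familiar in Malliavin calculus \cite{NP}, in place of the Paley--Zygmund inequality.

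A general $H^1$ solution never becomes analytic. We therefore compare every solution with the one that starts from $0$. For this solution we show that $M$ may be taken polynomial in $T$. This is a quantitative stochastic counterpart of the analyticity of the deterministic attractor, proved by Oliver and Titi \cite{OT}.

\section{Setting and main results}\label{sec:setting}

We treat two cases together. In the \emph{periodic case} $H=L^2(\T;\C)$. In the \emph{Dirichlet case} $H$ is the subspace of odd functions. We regard $H$ as a real Hilbert space with $\ip fg=\operatorname{Re}\int f\bar g$ and norm $\|\cdot\|$. We write $H^1$ for its Sobolev subspace, with $\|f\|_{H^1}^2=\|f\|^2+\|f_x\|^2$, and $P_N$ for the projection on the frequencies $|k|\le N$. For $\varrho\in[0,1]$ let
\begin{align*}
 \|f\|_{(\varrho)}=\|e^{\varrho|\partial_x|}f\|_{H^1}.
\end{align*}
These norms satisfy $\|fg\|_{(\varrho)}\le C\|f\|_{(\varrho)}\|g\|_{(\varrho)}$, with $C$ independent of $\varrho$.

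Let $Q:\R^m\to H$ map the standard basis to $b_1,\dots,b_m$. Then \eqref{eq:nls} reads $\dd u=F(u)\dd t+Q\dd W$, with
\begin{align*}
 F(u)=-i\nabla\cH(u)-\gamma u,\qquad
 \cH(u)=\frac12\int|u_x|^2+\frac14\int|u|^4 .
\end{align*}
The Hessian of $\cH$ is
\begin{align}\label{eq:hessian}
 \cH''(u)\phi=-\phi_{xx}+V_u\phi,\qquad V_u\phi=2|u|^2\phi+u^2\bar\phi .
\end{align}
The operator $V_u$ is symmetric and nonnegative, and $DF(u)=-i\cH''(u)-\gamma$.

Since $H^1$ is an algebra, the equation is locally well posed for every continuous driver $\omega$. The solution $\Phi_t(x,\omega)$ is locally Lipschitz in $(x,\omega)$, and higher Sobolev regularity persists as long as the $H^1$ norm is finite. For Brownian drivers the energy bound in Lemma~\ref{lem:drift} makes the solution almost surely global; see also \cite{DO}. We denote by $P_t$ the resulting Feller semigroup on $H^1$. Constants $C,c>0$ depend only on $\gamma$ and $Q$ unless we say otherwise.

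\subsection{The forcing}
\begin{definition}\label{def:forcing}
The forcing is \emph{saturating} if $\Ran Q\subset H$ consists of trigonometric polynomials and contains
\begin{align*}
 \C\oplus\C e^{ix}\quad\text{(periodic case)},\qquad
 \C\sin x\oplus\C\sin2x\quad\text{(Dirichlet case)}.
\end{align*}
\end{definition}

For example, $\sigma_0\dd B^0+\sigma_1e^{ix}\dd B^1$ is saturating when $B^0,B^1$ are independent complex Brownian motions and $\sigma_0\sigma_1\ne0$. Finitely many other modes may be forced as well.

\subsection{Main results}
Let $\mathcal W_d$ be the Wasserstein distance associated with $d(x,y)=1\wedge\|x-y\|_{H^1}$, and put
\begin{align*}
 U(x)=1+\|x\|^2+\cH(x).
\end{align*}

\begin{theorem}\label{thm:main}
Let $\gamma>0$ and let the forcing be saturating. Then $P_t$ has a unique invariant probability measure $\mu$ on $H^1$. It satisfies $\mu(U)<\infty$, and there are $C,\beta>0$ such that
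\begin{align}\label{eq:main}
 \mathcal W_d\bigl(P_t(x,\cdot),\mu\bigr)\le C\bigl(1+\|x\|_{H^1}\bigr)e^{-\beta t},
 \qquad x\in H^1,\ t\ge0 .
\end{align}
\end{theorem}

\begin{corollary}\label{cor:lipschitz}
Under the same assumptions, every $\varphi:H^1\to\R$ with Lipschitz constant at most one, bounded or not, satisfies
\begin{align*}
 |P_t\varphi(x)-\mu(\varphi)|\le CU(x)e^{-\beta t/2},\qquad x\in H^1,\ t\ge0 .
\end{align*}
\end{corollary}

Both statements are proved in Section~\ref{sec:assembly}.

\begin{remark}
The defocusing sign is essential to the proof. It makes every term of the conserved quantity \eqref{eq:I} nonnegative, and this gives the exponents in Lemma~\ref{lem:amplitude}. We do not treat the focusing equation or higher dimensions. We also do not claim a Wasserstein contraction between arbitrary pairs of initial laws.
\end{remark}

\section{A superlinear repair criterion}\label{sec:criterion}

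In this section $\cX$ is a separable Banach space with norm $\|\cdot\|$, and $d(x,y)=1\wedge\|x-y\|$. We consider a Markov process on $\cX$ with Feller semigroup $P_t$. The first two assumptions bring the process back to the origin.

\begin{assumption}\label{ass:drift}
There are a continuous function $U:\cX\to[1,\infty)$, bounded on bounded sets, and constants $\gamma,C_U>0$ such that $P_tU\le e^{-\gamma t}U+C_U$ for all $t\ge0$.
\end{assumption}

\begin{assumption}\label{ass:access}
For all $R,\varepsilon>0$ and all sufficiently large $n$,
\begin{align*}
 \inf_{U(x)\le R}P_n\bigl(x,\{y:\|y\|\le\varepsilon\}\bigr)>0 .
\end{align*}
\end{assumption}

The third assumption describes a sequence of repairs along the solution that starts from $0$. For $a\in(0,1]$ and $T_0>0$ put
\begin{align}\label{eq:stages}
 T_k=(1+a)^kT_0,\qquad t_0=0,\qquad t_{k+1}=t_k+T_k .
\end{align}
Note that $t_{k+1}\le2T_k/a$.

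\begin{assumption}\label{ass:repair}
There are $a\in(0,1]$ and $\varkappa>0$ such that the following holds for all sufficiently large $T_0$ and all $y$ with $\|y\|\le e^{-T_0}$. There are processes $u,\tilde u$ with $u_0=0$ and $\tilde u_0=y$, increasing $\sigma$-fields $\mathcal F_k$, and disjoint events $B_k\in\mathcal F_{k+1}$ such that:
\begin{enumerate}
\item $u_{t_k}$ and $\tilde u_{t_k}$ are $\mathcal F_k$-measurable, and for $t\ge t_k$ the conditional laws of $u_t$ and $\tilde u_t$ given $\mathcal F_k$ are $P_{t-t_k}(u_{t_k},\cdot)$ and $P_{t-t_k}(\tilde u_{t_k},\cdot)$;
\item $\PP(B_k)\le e^{-\varkappa T_k}$;
\item outside $B_0\cup\dots\cup B_k$ one has $\|u_t-\tilde u_t\|\le e^{-\varkappa T_k}$ for $t\in[t_k,t_{k+1}]$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:criterion}
Under Assumptions~\ref{ass:drift}--\ref{ass:repair} there is a unique invariant probability measure $\mu$. It satisfies $\mu(U)\le C_U$, and for some $C,\beta>0$,
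\begin{align*}
 \mathcal W_d\bigl(P_t(x,\cdot),\mu\bigr)\le CU(x)^{1/4}e^{-\beta t},\qquad x\in\cX,\ t\ge0 .
\end{align*}
\end{theorem}

\subsection{Proof of the criterion}

\begin{lemma}\label{lem:return}
For every $\varepsilon>0$ there are $n,c_*,C_*>0$ with the following property. Run independent copies of the process from $x$ and $y$, and let $\varsigma$ be the first positive multiple of $n$ at which both have norm at most $\varepsilon$. Then $\E e^{c_*\varsigma}\le C_*(U(x)+U(y))$.
\end{lemma}

\begin{proof}
Put $\bar U=U(x)+U(y)$ and $K=2C_U$. Choose $n$ so that $e^{-\gamma n}\le1/2$ and Assumption~\ref{ass:access} applies with $R=8K$. If $\bar U\le8K$, then $\PP(\varsigma=n)\ge p$ for some fixed $p>0$. Let $\Theta=\bar U+2K/p$. The expectation of $\Theta$ at time $n$, restricted to $\{\varsigma>n\}$, is at most
\begin{align*}
 \tfrac12\bar U+2K/p-K\quad\text{if }\bar U\le8K,\qquad
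 \tfrac58\bar U+2K/p\quad\text{if }\bar U>8K .
\end{align*}
Both bounds are at most $\vartheta\Theta$ for a fixed $\vartheta<1$. Iteration gives $\PP(\varsigma>jn)\le\vartheta^j\Theta$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Fix $T_0$ so large that Assumption~\ref{ass:repair} applies and $\sum_ke^{-\varkappa T_k/4}\le1/16$. Apply Lemma~\ref{lem:return} with $\varepsilon=e^{-T_0}$. Let $\varphi:\cX\to[0,1]$ be $1$-Lipschitz. For $0<\beta\le c_*/4$ define
\begin{align*}
 g(t)=\sup_{\|y\|\le\varepsilon}|P_t\varphi(y)-P_t\varphi(0)|,\qquad
 G(t)=1+\sup_{s\le t}e^{\beta s}g(s)<\infty .
\end{align*}

\emph{Step 1: Arbitrary initial states.}
Use the Markov property at $\varsigma$ and compare both copies with the origin. With Jensen's inequality this gives
\begin{align}\label{eq:pair}
\begin{split}
 |P_t\varphi(x)-P_t\varphi(y)|
 &\le\PP(\varsigma>t)+2\E\bigl[g(t-\varsigma);\varsigma\le t\bigr]\\
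 &\le2G(t)e^{-\beta t}\bigl(C_*(U(x)+U(y))\bigr)^{\beta/c_*}.
\end{split}
\end{align}

\emph{Step 2: Small initial states.}
Let $\|y\|\le\varepsilon$, and take $u,\tilde u$ from Assumption~\ref{ass:repair}. By Assumption~\ref{ass:drift}, $\E[U(u_t)+U(\tilde u_t)]\le C'$ uniformly in $t$ and $y$. Decrease $\beta$ so that $(C_*C')^{\beta/c_*}\le2$ and $2\beta/a\le\varkappa/4$.

Let $t\in[t_k,t_{k+1}]$. The event $B_k$ and the complement of $B_0\cup\dots\cup B_k$ each contribute at most $e^{-\varkappa T_k}$ to $|\E[\varphi(\tilde u_t)-\varphi(u_t)]|$. On $B_j$ with $j<k$, condition on $\mathcal F_{j+1}$ and apply \eqref{eq:pair}. The Cauchy--Schwarz and Jensen inequalities give
\begin{align*}
 |P_t\varphi(y)-P_t\varphi(0)|
 \le2e^{-\varkappa T_k}+4G(t)\sum_{j<k}e^{-\beta(t-t_{j+1})}\PP(B_j)^{1/2}.
\end{align*}
Since $\beta t_{j+1}\le\varkappa T_j/4$, we obtain $e^{\beta t}g(t)\le2+G(t)/4$. The function $G$ is nondecreasing, so $G\le3+G/4$, that is, $G\le4$.

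\emph{Step 3: Conclusion.}
By \eqref{eq:pair} and Kantorovich duality,
\begin{align*}
 \mathcal W_d\bigl(P_t(x,\cdot),P_t(y,\cdot)\bigr)\le C(U(x)+U(y))^{1/4}e^{-\beta t}.
\end{align*}
Integrate in $y$ against $P_s(x,\cdot)$. This shows that $P_t(x,\cdot)$ is Cauchy for the complete metric $\mathcal W_d$, and that it converges at the stated rate to a limit $\mu$ independent of $x$. The Feller property makes $\mu$ invariant, and Fatou's lemma gives $\mu(U)\le C_U$. Since $P_t\varphi\to\mu(\varphi)$ pointwise, dominated convergence shows that there is no other invariant probability measure.
\end{proof}

\subsection{Gaussian compensation on one window}
We next turn a linear control, which may depend on the whole noise path, into an exact coupling. Finite-dimensional transformations of the noise serve this purpose in \cite{KNS,LL,LLL}. We use piecewise constant shifts, so the control need not depend regularly on the path.

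\begin{lemma}\label{lem:cubes}
Let $0<\varepsilon\le\ell\le1$. Suppose that $s:\R^D\to\R^D$ is constant on each half-open cube of the grid $\ell\Z^D$, and that $|s|\le\varepsilon$. Then there is a coupling $(z,z')$ of two standard Gaussian vectors such that
\begin{align*}
 \PP\{z'\ne z+s(z)\}\le CD\varepsilon/\ell ,
\end{align*}
with an absolute constant $C$. If $s$ depends measurably on a parameter, so does the coupling.
\end{lemma}

\begin{proof}
Let $\mathsf g$ be the Gaussian density. Put $\mathsf m(z)=\min\{\mathsf g(z),\mathsf g(z+s(z))\}$ if $z$ and $z+s(z)$ lie in the same cube, and $\mathsf m(z)=0$ otherwise. Push $\mathsf m(z)\dd z$ forward by $z\mapsto(z,z+s(z))$. Both marginals are dominated by $\mathsf g$, because on each cube we translate a subset into the same cube. Adding the normalized product of the two deficits gives a coupling, defined by an explicit formula.

The missing mass has two parts. The probability that some coordinate of $z$ is within $\varepsilon$ of $\ell\Z$ is at most $CD\varepsilon/\ell$. Moreover,
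\begin{align*}
 \int\bigl(\mathsf g(z)-\mathsf g(z+s(z))\bigr)_+\dd z\le\varepsilon\,\E|z|+\varepsilon^2/2\le2D\varepsilon .
\end{align*}
These two bounds prove the lemma.
\end{proof}

Let $0<\tau\le1$. Equip $\Omega_\tau=C_0([0,\tau];\R^m)$ with the supremum norm, and put $(\iota h)(t)=\int_0^th$. Let $\mathcal B\subset\cX\times\Omega_\tau$ be open and convex. Let $\Psi:\mathcal B\to\cX$ be $C^2$, with first and second derivatives bounded by $C_\Psi$. Write $J=D_x\Psi$ and $Ah=D_\omega\Psi[\iota h]$. Let $P$ be a projection in $\cX$ of norm at most one.

\begin{proposition}\label{prop:gaussian}
There is $r_*=r_*(C_\Psi,m)>0$ such that the following holds for $r\le r_*$ and $\delta\le1$. Let $\mathcal R$ be a set whose $\frac12$-neighborhood lies in $\mathcal B$. Suppose that at each point of $\mathcal R$, for every $g\in P\cX$, there is $h\in L^2(0,\tau;\R^m)$ with
\begin{align}\label{eq:control-hyp}
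 \|h\|_{L^2}\le r^{-1/200}\|g\|,\qquad\|Ah-g\|\le\delta\|g\| .
\end{align}
Then there is a Borel family of couplings $(W,W')$ of Wiener measure with itself, indexed by $(x,y)\in\cX^2$, with the following property. Outside an event of probability at most $r^{1/5}$, if $(x,W)\in\mathcal R$ and $\phi=y-x$ satisfies $\|\phi\|\le r^{0.99}$, then $\|W'-W\|_{\Omega_\tau}\le r^{0.98}$ and
\begin{align}\label{eq:one-window}
 \bigl\|\Psi(y,W')-\Psi(x,W)-(I-P)J\phi\bigr\|\le\delta\|PJ\phi\|+r^{1.1},
\end{align}
where $J=J(x,W)$.
\end{proposition}

\begin{proof}
Divide $[0,\tau]$ into $n=\lceil r^{-1/4}\rceil$ equal intervals. Identify the step functions on this grid, with their $L^2$ norm, with $\R^D$, where $D=mn$. Then $W=\iota z+W^\dagger$, where $z$ is a standard Gaussian vector and the concatenation of bridges $W^\dagger$ is independent of $z$.

Partition the values of $x$, $\phi$ and $W^\dagger$ into countably many Borel sets of diameter at most $r^2$. Partition the values of $z$ into cubes of side $r^{1/2}$. We call the products of these sets cells. Within one cell, $(x,\omega)$ varies by at most $Cr^{1/2}\sqrt D\le Cr^{3/8}$.

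Suppose that a cell contains a point $(x_*,\phi_*,\omega_*)$ with $(x_*,\omega_*)\in\mathcal R$ and $\|\phi_*\|\le r^{0.99}$. Fix one such point and write $J_*,A_*$ for the derivatives there. Apply \eqref{eq:control-hyp} with $g=-PJ_*\phi_*$. The resulting control satisfies $\|h\|_{L^2}\le r^{0.98}$. Let $\bar h\in\R^D$ be its orthogonal projection on the step functions. Since $\iota(h-\bar h)$ vanishes on the grid,
\begin{align*}
 \|\iota(h-\bar h)\|_{\Omega_\tau}\le n^{-1/2}\|h\|_{L^2}\le r^{1.105}.
\end{align*}
On all other cells set $\bar h=0$. There are countably many cells, so $\bar h$ is a Borel function.

Given $(x,\phi,W^\dagger)$, apply Lemma~\ref{lem:cubes} to the shift $\bar h$ and put $W'=\iota z'+W^\dagger$. Then $W'=W+\iota\bar h$ outside an event of probability at most $Cr^{-1/4+0.98-1/2}\le r^{1/5}$. If in addition $(x,W)\in\mathcal R$ and $\|\phi\|\le r^{0.99}$, then the cell is of the first kind. The $C^2$ bounds give
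\begin{align*}
 \Psi(y,W')-\Psi(x,W)=J_*\phi_*+A_*h+O(r^{1.105}),\qquad
 J\phi=J_*\phi_*+O(r^{1.3}).
\end{align*}
Together with $\|A_*h+PJ_*\phi_*\|\le\delta\|PJ_*\phi_*\|$, this proves \eqref{eq:one-window}.
\end{proof}

\section{Exponential mixing for the Schr\"odinger equation}\label{sec:nls}

We check the assumptions of Theorem~\ref{thm:criterion} with $\cX=H^1$. We first bound the amplitude of the solution that starts from $0$. We then prove that it is stable at high frequencies and analytic. Analyticity allows us to control the low frequencies, and the repair combines these two facts. From now on
\begin{align}\label{eq:a}
 a=\tfrac12\min\{\gamma,\tfrac1{10}\}.
\end{align}

\subsection{The Lyapunov structure and the reference solution}

\begin{lemma}\label{lem:drift}
Assumptions~\ref{ass:drift} and \ref{ass:access} hold for $U=1+\|\cdot\|^2+\cH$.
\end{lemma}

\begin{proof}
The Hamiltonian part of $F$ preserves $U$, and $DU(u)u\ge2(U-1)$. By \eqref{eq:hessian}, the It\^o correction is at most $C(1+\|u\|^2)\le CU^{1/2}$. Hence the drift of $U(u_t)$ is at most $-\gamma U+C$. This gives Assumption~\ref{ass:drift} after the usual regularization and localization.

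With zero driver, $U(u_t)-1\le e^{-2\gamma t}U(u_0)$. So for large $n$, every solution with $U(u_0)\le R$ satisfies $\|u_n\|_{H^1}\le\varepsilon/2$. These solutions are uniformly bounded in $H^1$. By Lipschitz dependence on the driver, $\|u_n\|_{H^1}\le\varepsilon$ whenever $\sup_{[0,n]}|W|$ is small enough in terms of $R,n,\varepsilon$. This event has positive probability.
\end{proof}

In the rest of this section, $u_t=\Phi_t(0,W)$ denotes the \emph{reference solution}. It is smooth in space. The equation $iu_t+u_{xx}=|u|^2u$ conserves
\begin{align}\label{eq:I}
 \cI(u)=\int|u_{xx}|^2+3|u|^2|u_x|^2+\tfrac12\bigl(\partial_x|u|^2\bigr)^2+\tfrac12|u|^6 .
\end{align}
This is the fifth integral of the Zakharov--Shabat hierarchy \cite{ZS,KT}, written for $u=\sqrt2\,q$, where $iq_t+q_{xx}=2|q|^2q$. Define
\begin{align}\label{eq:Y}
 Y=(1+\cI(u))^{1/3}.
\end{align}

\begin{lemma}\label{lem:amplitude}
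One has
\begin{align}\label{eq:Y-bounds}
 \|u\|_{L^\infty}\le CY^{3/5},\qquad\|u\|_{H^1}\le CY,\qquad\|F(u)\|\le CY^{3/2}.
\end{align}
There are $C_1,c>0$ such that, for large $T$ and $t_*\le2T/a$, the event $\mathcal G(T,t_*)$ defined by
\begin{align}\label{eq:good}
\begin{gathered}
 \sup_{t\le t_*}Y_t+\int_0^{t_*}Y_t\dd t\le C_1T,\\
 |W_t-W_s|\le T^{1/2}|t-s|^{1/3}\quad\text{for }s,t\le t_*,\ |t-s|\le1,
\end{gathered}
\end{align}
has probability at least $1-e^{-cT}$.
\end{lemma}

\begin{proof}
By \eqref{eq:I}, $\|u\|_{L^6}\le CY^{1/2}$ and $\|u_{xx}\|+\|uu_x\|\le CY^{3/2}$. Thus $\|u_x\|^2\le\|u\|\|u_{xx}\|\le CY^2$, and
\begin{align*}
 \|u\|_{L^\infty}^5\le C\|u\|_{L^5}^5+5\int|u|^4|u_x|
 \le CY^{5/2}+5\|u\|_{L^6}^3\|uu_x\|\le CY^3 .
\end{align*}
This proves \eqref{eq:Y-bounds}.

Each term of $\cI$ is nonnegative and homogeneous of degree at least two, so $D\cI(u)u\ge2\cI(u)$. For $b=b_j$ we have
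\begin{align*}
 |D\cI(u)b|&\le C\Bigl(\|u_{xx}\|+\int|u||u_x|^2+|u|^2|u_x|+|u|^5\Bigr)\le CY^{5/2},\\
 |D^2\cI(u)(b,b)|&\le C\Bigl(1+\int|u_x|^2+|u|^4\Bigr)\le CY^2 .
\end{align*}
It\^o's formula and the concavity of the cube root give
\begin{align*}
 \dd Y\le\bigl(-\tfrac23\gamma Y+C\bigr)\dd t+\dd\mathsf M,\qquad\dd\langle\mathsf M\rangle\le CY\dd t,
\end{align*}
for a continuous local martingale $\mathsf M$. Hence
\begin{align*}
 Y_t+\frac\gamma3\int_0^tY_s\dd s\le1+Ct+\mathsf M_t-c\langle\mathsf M\rangle_t .
\end{align*}
By the exponential martingale inequality, $\sup_t(\mathsf M_t-c\langle\mathsf M\rangle_t)\le T$ with probability at least $1-e^{-2cT}$. This gives the first condition in \eqref{eq:good}. The H\"older seminorm of $W$ on an interval of length two has Gaussian tails. A union bound over $O(T)$ such intervals gives the second condition.
\end{proof}

\subsection{High-frequency stability and analyticity}\label{sec:high}
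Throughout this subsection we work on $\mathcal G(T,t_*)$, with $T$ large and $t\le t_*$. The estimates are pathwise, and they do not use the parity of $\phi$.

We first smooth the noise in time. For $\epsilon\in(0,1]$ with $\zeta:=T^{1/2}\epsilon^{1/3}\le1$, set
\begin{align*}
 W^\epsilon_t=\frac1\epsilon\int_{t-\epsilon}^tW_s\dd s,\qquad
 z=Q(W-W^\epsilon),\qquad v=u-z,
\end{align*}
where $W_s=0$ for $s<0$. Then $|W-W^\epsilon|\le\zeta$, $|\dot W^\epsilon|\le\zeta/\epsilon$ and $\partial_tv=F(u)+Q\dot W^\epsilon$. The first two bounds in \eqref{eq:Y-bounds} hold for $v$ as well. Define the nonnegative quadratic form
\begin{align}\label{eq:energy}
 \cE_t(\phi)=\ip{\cH''(v_t)\phi}\phi,\qquad
 \|\phi_x\|^2\le\cE_t(\phi)\le\|\phi_x\|^2+CY^{6/5}\|\phi\|^2 .
\end{align}

\begin{lemma}\label{lem:energy}
Let $\Pi$ be $I$ or $I-P_N$. Suppose that $\phi=\Pi\phi$ is smooth in space and solves $\partial_t\phi=\Pi DF(u)\phi+f$. Then $\cE=\cE_t(\phi_t)$ satisfies
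\begin{align}\label{eq:energy-ineq}
\begin{split}
 \frac{\dd\cE}{\dd t}+2\gamma\cE
 &\le CY^{21/10}\|\phi\|_{L^4}^2+C\frac\zeta\epsilon Y^{3/5}\|\phi\|^2\\
 &\quad+C\cE^{1/2}\Bigl(\zeta Y\|\phi\|_{H^1}+\zeta Y^{6/5}\|\phi\|+Y^{3/5}\|f\|_{H^1}\Bigr).
\end{split}
\end{align}
\end{lemma}

\begin{proof}
Write $\partial_t\phi=-\gamma\phi-i\Pi\cH''(v)\phi+g+f$, where $g=-i\Pi(V_u-V_v)\phi$. Since $\ip\psi{i\Pi\psi}=0$ for every $\psi$,
\begin{align*}
 \frac{\dd\cE}{\dd t}+2\gamma\cE=\ip{(\partial_tV_v)\phi}\phi+2\ip{\cH''(v)\phi}{g+f}.
\end{align*}
The first term is at most $6\int|v||\partial_tv||\phi|^2$. By \eqref{eq:Y-bounds}, it is bounded by the first line of \eqref{eq:energy-ineq}. The second term is at most $2\cE^{1/2}\cE_t(g+f)^{1/2}$. The coefficients of $V_u-V_v$ are bilinear in $z$ and $u+v$. Therefore
\begin{align*}
 \|g\|_{H^1}\le C\zeta Y\|\phi\|_{H^1},\qquad\|g\|\le C\zeta Y^{3/5}\|\phi\| .
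\end{align*}
Now \eqref{eq:energy} gives the second line of \eqref{eq:energy-ineq}.
\end{proof}

\begin{proposition}\label{prop:high}
Let $N=\lceil T^{9/10}\rceil$, $\Pi=I-P_N$ and $\epsilon=T^{-9/5}$. Let $S_{s,t}$ be the propagator of $\partial_t\phi=\Pi DF(u)\phi$ on $\Pi H^1$. For $\phi\in\Pi H^1$ and $s\le t\le t_*$,
\begin{gather}
 \tfrac12\|\phi\|_{H^1}^2\le\cE_t(\phi)\le2\|\phi\|_{H^1}^2,\label{eq:equiv}\\
 \cE_t(S_{s,t}\phi)^{1/2}\le\exp\Bigl(-\gamma(t-s)+CT^{-1/10}\int_s^tY\Bigr)\cE_s(\phi)^{1/2}.\label{eq:high}
\end{gather}
\end{proposition}

\begin{proof}
On $\Pi H^1$ we have $\|\phi\|\le N^{-1}\|\phi_x\|$ and $\|\phi\|_{L^4}^2\le\|\phi\|_{L^\infty}\|\phi\|\le CN^{-3/2}\|\phi_x\|^2$. Since $Y\le C_1T$, \eqref{eq:equiv} follows from \eqref{eq:energy}. Here $\zeta=T^{-1/10}$ and $\zeta/\epsilon=T^{17/10}$. Hence
\begin{align*}
 Y^{21/10}N^{-3/2}\le CT^{-1/4}Y,\qquad
 \frac\zeta\epsilon Y^{3/5}N^{-2}\le T^{-1/10}Y,\qquad
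 \zeta Y+\zeta Y^{6/5}N^{-1}\le CT^{-1/10}Y .
\end{align*}
So the right side of \eqref{eq:energy-ineq}, with $f=0$, is at most $CT^{-1/10}Y\cE$. Gronwall's inequality proves \eqref{eq:high} for smooth $\phi$. The general case follows by density.
\end{proof}

The same energy bounds all derivatives of the reference solution.

\begin{proposition}\label{prop:analytic}
There is $C_2\ge1$ such that, with $M=\lceil T^{C_2}\rceil$,
\begin{align*}
 \sup_{t\le t_*}\|u_t\|_{(1/M)}\le M\qquad\text{on }\mathcal G(T,t_*).
\end{align*}
\end{proposition}

\begin{proof}
Take $\Pi=I$ and $\epsilon=T^{-15/2}$, so that $\zeta=T^{-2}$. We have $\|\phi\|_{L^4}^2\le C\|\phi\|_{H^1}\|\phi\|$ and $\|\phi\|_{H^1}\le\cE^{1/2}+\|\phi\|$. Since $\zeta Y\le C_1/T$, Young's inequality turns \eqref{eq:energy-ineq} into
\begin{align*}
 \frac{\dd\cE}{\dd t}\le-\gamma\cE+T^C\bigl(\|\phi\|^2+\|f\|_{H^1}^2\bigr).
\end{align*}
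If $\phi_0=0$, it follows that
\begin{align}\label{eq:gain}
 \sup_{t\le t_*}\|\phi\|_{H^1}\le T^C\sup_{t\le t_*}\bigl(\|\phi\|+\|f\|_{H^1}\bigr).
\end{align}

Apply this to $\phi=\partial_x^nv$, where $n\ge1$. This function vanishes at $t=0$. It solves $\partial_t\phi=DF(u)\phi+f$ with
\begin{align*}
 f=DF(u)\partial_x^nz+\partial_x^nQ\dot W^\epsilon
 -i\sum_{\substack{j+k+l=n\\ j,k,l<n}}\frac{n!}{j!\,k!\,l!}\,
 \partial_x^ju\,\partial_x^k\bar u\,\partial_x^lu .
\end{align*}
The first two terms have $H^1$ norm at most $T^CC^n$, because $\Ran Q$ consists of trigonometric polynomials. Also $\|\phi\|\le\|\partial_x^{n-1}u\|_{H^1}+C^n$. Put $\alpha_n=\sup_{t\le t_*}\|\partial_x^nu\|_{H^1}/n!$, which is finite. Then \eqref{eq:gain} gives, with $K=T^C\ge1$ independent of $n$,
\begin{align*}
 \alpha_0\le K,\qquad
 \alpha_n\le K\Bigl(\alpha_{n-1}+1+\sum_{\substack{j+k+l=n\\ j,k,l<n}}\alpha_j\alpha_k\alpha_l\Bigr).
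\end{align*}
At least two indices are nonzero in each term of the sum. Let $\varrho=(100K^4)^{-1}$ and $\Sigma_n=\sum_{j=1}^n\alpha_j\varrho^j$. Then
\begin{align*}
 \Sigma_n\le K\bigl(\varrho(K+\Sigma_{n-1})+2\varrho+3K\Sigma_{n-1}^2+\Sigma_{n-1}^3\bigr).
\end{align*}
By induction, $\Sigma_n\le(10K^2)^{-1}$ for all $n$. Expanding the exponential gives $\|u_t\|_{(\varrho)}\le\sum_n\alpha_n\varrho^n\le2K$. This proves the claim.
\end{proof}

\subsection{A quantitative Malliavin observability estimate}\label{sec:observability}
For an initial state $x$ and a driver $\omega\in\Omega_\tau$, let $J_{s,t}$ be the tangent flow along $\Phi_\cdot(x,\omega)$, and let
\begin{align*}
 Ah=\int_0^\tau J_{t,\tau}Qh(t)\dd t=D_\omega\Phi_\tau(x,\omega)[\iota h].
\end{align*}

\begin{proposition}\label{prop:control}
There are $\kappa\ge100$ and $C<\infty$ such that the following holds for all large integers $M$. Let $1\le N\le M$, $L=M^3$ and $\frac12L^{-\kappa}\le\tau\le L^{-\kappa}$. For every $x$ with $\|x\|_{(1/M)}\le M$ there is a Borel set $\Omega(x)\subset\{\|\omega\|_{\Omega_\tau}\le1\}$, of Wiener measure at least $1-e^{-M}$, with this property. If $\omega\in\Omega(x)$ and $g\in P_NH$, there is $h\in L^2(0,\tau;\R^m)$ such that
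\begin{align}\label{eq:control}
 \|h\|_{L^2}\le L^{CN}\|g\|_{H^1},\qquad\|Ah-g\|_{H^1}\le\tau^{3/4}\|g\|_{H^1}.
\end{align}
\end{proposition}

The error in \eqref{eq:control} is measured in the full $H^1$ norm. Thus the control barely disturbs the high frequencies. The proof has an algebraic input, given next, and a probabilistic input, Lemma~\ref{lem:cell}.

\subsubsection{Quantitative Fourier generation}
For $b\in\Ran Q$ let $\cM_b=-iV_b$.

\begin{lemma}\label{lem:words}
There is $C_0\ge1$ with the following property. For all $N\ge1$ and $\eta\in H$ there are $0\le n\le C_0N$ and unit vectors $\mathbf e_0,\dots,\mathbf e_n\in\R^m$ such that
\begin{align}\label{eq:word}
 \bigl|\ip\eta{\cM_{Q\mathbf e_1}\cdots\cM_{Q\mathbf e_n}Q\mathbf e_0}\bigr|\ge C_0^{-N}\|P_N\eta\| .
\end{align}
\end{lemma}

\begin{proof}
If $b$ and $ib$ belong to $\Ran Q$, then $\cM_b+\cM_{ib}$ is multiplication by $-4i|b|^2$.

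In the periodic case take $b=1$, $1+e^{ix}$ and $i+e^{ix}$. Then $|b|^2$ equals $1$, $2+2\cos x$ and $2+2\sin x$. So multiplication by $i$, $i\cos x$ and $i\sin x$ are fixed real combinations of operators $\cM_b$. Multiplication by $e^{\pm ix}=-i\cdot i\cos x\pm i\sin x$ is then a fixed real polynomial of degree two in these operators. We apply it repeatedly to $1$ and $i$.

In the Dirichlet case take $b=\sin x$, which gives multiplication by $i\sin^2x$. Starting from $\sin x$ and $\sin2x$, use the identity
\begin{align*}
 \alpha\sin(k+2)x=2\alpha\sin kx-\alpha\sin(k-2)x+4(i\sin^2x)(i\alpha\sin kx),\qquad\alpha\in\{\pm1,\pm i\}.
\end{align*}

In both cases each vector of the real Fourier basis of $P_NH$ is a real combination of words as in \eqref{eq:word}. The words have length at most $CN$, and the absolute values of the coefficients sum to at most $C^N$. Some unit basis vector $e$ satisfies $|\ip\eta e|\ge(4N+2)^{-1/2}\|P_N\eta\|$. One of the words in its expansion then satisfies \eqref{eq:word}.
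\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:control}}
Let $F_L=P_LF$, viewed as a vector field on $P_LH$. We consider the Galerkin system and its adjoint,
\begin{align}\label{eq:galerkin}
 \dd X=F_L(X)\dd t+Q\dd W,\qquad\dot p=-DF_L(X)^*p .
\end{align}
These are finite-dimensional equations. We may therefore solve both forward in time, and for deterministic initial data the pair $(X,p)$ is a Markov process. Bernstein's inequality $\|X\|_{L^\infty}^2\le CL\|X\|^2$ gives
\begin{align}\label{eq:galerkin-bounds}
 \|F_L(X)\|\le CL^4,\qquad\|DF_L(X)\|\le CL^3\qquad\text{if }\|X\|\le3L .
\end{align}
Take $X_0=P_Lx$. Let $\kappa=\max\{100,\kappa_0\}$, with $\kappa_0$ from Lemma~\ref{lem:cell}. On $\Omega_0=\{\|W\|_{\Omega_\tau}\le1\}$, Lemma~\ref{lem:short} gives $\|X_t\|\le3M\le L$. Hence, on $\Omega_0$,
\begin{align}\label{eq:p-slow}
 \|\dot p_t\|\le CL^3\|p_0\|,\qquad\|p_t-p_0\|\le\tfrac12\tau^{9/10}\|p_0\|\qquad(t\le\tau).
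\end{align}

\emph{Step 1: One adjoint state.}
Let
\begin{align*}
 \Sigma=\{p_0\in P_LH:\|p_0\|=1,\ \|P_Np_0\|\ge\tau^{9/10}\},
\end{align*}
and fix $p_0\in\Sigma$. Divide $[0,\tau]$ into $L^3$ intervals of length $\theta=\tau L^{-3}$. Put $\varepsilon_0=\theta^{C_3N}$, with $C_3$ from Lemma~\ref{lem:cell}. Let $E_j$ be the event that
\begin{align*}
 \|X\|\le L,\qquad\|p\|\le2,\qquad\|P_Np\|\ge\theta
\end{align*}
at the start of the $j$th interval, and that $|Q^*p|<\varepsilon_0$ throughout this interval. By Lemma~\ref{lem:cell} and the Markov property, $E_j$ has conditional probability at most $1/2$ given the past of that interval. On $\Omega_0$ the three starting conditions hold for every $j$, by \eqref{eq:p-slow}. Therefore
\begin{align}\label{eq:one-state}
 \PP\Bigl(\Omega_0\cap\Bigl\{\sup_{t\le\tau}|Q^*p_t|<\varepsilon_0\Bigr\}\Bigr)\le2^{-L^3}.
\end{align}

\emph{Step 2: All adjoint states.}
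Choose a net in $\Sigma$ of mesh $\varepsilon_0/(4\|Q\|)$. Since $\dim P_LH\le4L+2$, it can be taken with at most $\exp(CLN\log L)\le e^{L^2}$ points. Let $\Omega(x)$ be $\Omega_0$ with the events in \eqref{eq:one-state} removed for all points of the net. Its complement has probability at most $Ce^{-c/\tau}+e^{L^2}2^{-L^3}\le e^{-M}$.

On $\Omega(x)$, linearity and \eqref{eq:p-slow} give $\sup_t|Q^*p_t|\ge\varepsilon_0/2$ for every $p_0\in\Sigma$. As $Q^*p$ is $CL^3$-Lipschitz in time, $\|Q^*p\|_{L^2(0,\tau)}\ge\varepsilon_0^2\ge L^{-CN}$. By homogeneity, every $p_0\in P_LH$ satisfies
\begin{align*}
 \|P_Np_0\|\le L^{CN}\|Q^*p\|_{L^2(0,\tau)}+\tau^{9/10}\|p_0\| .
\end{align*}
Let $A_L$ be the analogue of $A$ for the Galerkin system. If $p_\tau=\eta$, then $A_L^*\eta=Q^*p$. Using \eqref{eq:p-slow} again, we obtain the observability inequality
\begin{align}\label{eq:observability}
 \|P_N\eta\|\le L^{CN}\|A_L^*\eta\|_{L^2}+4\tau^{9/10}\|\eta\|,\qquad\eta\in P_LH .
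\end{align}

\emph{Step 3: Duality and removal of the truncation.}
The right side of \eqref{eq:observability} is the support function of the compact convex set
\begin{align*}
 \{A_Lh+e:\|h\|_{L^2}\le L^{CN},\ e\in P_LH,\ \|e\|\le4\tau^{9/10}\}.
\end{align*}
So this set contains the unit ball of $P_NH$. For $g\in P_NH$ we thus find $h$ with $\|h\|_{L^2}\le L^{CN}\|g\|$ and $\|A_Lh-g\|_{H^1}\le8L\tau^{9/10}\|g\|$. Lemma~\ref{lem:short} with $\varrho=1/M$ gives
\begin{align*}
 \|(A-A_L)h\|_{H^1}\le CMe^{-M^2}L^{CN}\|g\| .
\end{align*}
Since $N\le M$ and $\kappa\ge100$, the sum of the two errors is at most $\tau^{3/4}\|g\|$ for large $M$. This proves \eqref{eq:control}. \qed

\subsection{Superlinear repair}

\begin{proposition}\label{prop:repair}
Assumption~\ref{ass:repair} holds with $a$ given by \eqref{eq:a}.
\end{proposition}

\begin{proof}
In this proof all norms are those of $H^1$. We call $[t_k,t_{k+1}]$ the $k$th stage. On this stage put
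\begin{align*}
 T=T_k,\quad r=e^{-T},\quad N=\lceil T^{9/10}\rceil,\quad\Pi=I-P_N,\quad M=\lceil T^{C_2}\rceil,\quad L=M^3 .
\end{align*}
Choose $\tau\in[\frac12L^{-\kappa},L^{-\kappa}]$ with $T/\tau$ an integer. Divide the stage into windows $[s_j,s_{j+1}]$ of length $\tau$, with $s_0=t_k$.

\emph{Step 1: Construction of the coupling.}
Since $N\log L=o(T)$, the cost in \eqref{eq:control} is at most $r^{-1/200}$ for large $T$. By Lemma~\ref{lem:short} and Proposition~\ref{prop:control}, we may apply Proposition~\ref{prop:gaussian} with $\Psi=\Phi_\tau$, $P=P_N$, $\delta=\tau^{3/4}$ and
\begin{align*}
 \mathcal R=\{(x,\omega):\|x\|_{(1/M)}\le M,\ \omega\in\Omega(x)\}.
\end{align*}
Start $u$ at $0$ and $\tilde u$ at $y$. On each window, drive them by the coupling indexed by $(u_{s_j},\tilde u_{s_j})$. Given the joint past, each driver has a Wiener increment on the next window. Hence both drivers are Brownian motions, and property (1) of Assumption~\ref{ass:repair} holds with $\mathcal F_k$ the joint past at time $t_k$. In particular $u$ is a reference solution.

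Write $\phi_j=\tilde u_{s_j}-u_{s_j}$ and $J=J_{s_j,s_{j+1}}$. Call the window \emph{defective} if $\|u_{s_j}\|_{(1/M)}\le M$ and $\|\phi_j\|\le r^{0.99}$, but one of the following two bounds fails:
\begin{align}\label{eq:window}
 \sup_{s_j\le t\le s_{j+1}}\|\tilde u_t-u_t\|\le r^{1/2},\qquad
 \|\phi_{j+1}-\Pi J\phi_j\|\le\tau^{3/4}\|P_NJ\phi_j\|+r^{1.1}.
\end{align}
By Propositions~\ref{prop:gaussian} and \ref{prop:control} and the Lipschitz bound in Lemma~\ref{lem:short}, a window is defective with probability at most $r^{1/5}+e^{-M}$. The number of windows is polynomial in $T$.

Say that the stage \emph{fails} if it contains a defective window or if $\mathcal G(T,t_{k+1})$ does not occur. Let $B_k$ be the event that stage $k$ is the first to fail. Then $B_k\in\mathcal F_{k+1}$. By Lemma~\ref{lem:amplitude}, $\PP(B_k)\le e^{-\varkappa T_k}$ for some $\varkappa\in(0,1/2]$ that does not depend on $T_0$ once $T_0$ is large.

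\emph{Step 2: One window.}
Suppose that the stage does not fail. Proposition~\ref{prop:analytic} gives $\|u_t\|_{(1/M)}\le M$ throughout the stage. So \eqref{eq:window} holds whenever $\|\phi_j\|\le r^{0.99}$.

Let $S=S_{s_j,s_{j+1}}$ be as in Proposition~\ref{prop:high}. The free damped flow commutes with $P_N$, and $\|V_u\|_{H^1\to H^1}\le CM^2$. Duhamel's formula therefore gives
\begin{align*}
 \|\Pi JP_N\|+\|P_NJ\Pi\|\le CM^2\tau,\qquad\|\Pi J\Pi-S\Pi\|\le CM^4\tau^2 .
\end{align*}
For the second bound, note that $\Pi J_{s_j,t}\Pi\phi$ solves the projected equation with the source $-i\Pi V_uP_NJ_{s_j,t}\Pi\phi$. Since $\tau\le M^{-300}$, \eqref{eq:window} becomes
\begin{align}\label{eq:recursion}
 \phi_{j+1}=S\Pi\phi_j+e_j,\qquad
 \|e_j\|\le\tau^{1/2}\|P_N\phi_j\|+\tau^{3/2}\|\Pi\phi_j\|+r^{1.1}.
\end{align}
Define the norms
\begin{align*}
 |\phi|_j=\cE_{s_j}(\Pi\phi)^{1/2}+\|P_N\phi\| .
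\end{align*}
By \eqref{eq:equiv}, $\frac12\|\phi\|\le|\phi|_j\le3\|\phi\|$. Let $g_j$ be the exponent in \eqref{eq:high} on this window. Then $e^{g_j}\ge1/2\ge3\tau^{1/2}$. From \eqref{eq:high} and \eqref{eq:recursion} we obtain
\begin{align}\label{eq:norm-recursion}
 |\phi_{j+1}|_{j+1}\le e^{g_j}\cE_{s_j}(\Pi\phi_j)^{1/2}+3\|e_j\|
 \le e^{g_j+12\tau^{3/2}}|\phi_j|_j+3r^{1.1}.
\end{align}

\emph{Step 3: One stage.}
Suppose in addition that $\|\phi_0\|\le r$. By \eqref{eq:good}, for $j\le l$,
\begin{align*}
 \sum_{j\le n<l}\bigl(g_n+12\tau^{3/2}\bigr)\le-\gamma(s_l-s_j)+CT^{9/10}.
\end{align*}
If $\|\phi_j\|\le r^{0.99}$ for all $j<l$, then \eqref{eq:norm-recursion} gives
\begin{align}\label{eq:stage}
 \|\phi_l\|\le Ce^{CT^{9/10}}\Bigl(e^{-\gamma(s_l-s_0)}r+\frac T\tau\,r^{1.1}\Bigr).
\end{align}
For large $T$ the right side is at most $r^{0.99}$. By induction, \eqref{eq:stage} holds for all $l$. At the end of the stage $s_l-s_0=T$. By \eqref{eq:a}, the right side of \eqref{eq:stage} is then at most $r^{1+a}=e^{-T_{k+1}}$.

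Thus a stage that does not fail carries the bound $e^{-T_k}$ at time $t_k$ to the bound $e^{-T_{k+1}}$ at time $t_{k+1}$. By \eqref{eq:window}, the separation is at most $e^{-T_k/2}$ in between. Since $\|y\|\le e^{-T_0}$, property (3) follows by induction on $k$.
\end{proof}

\subsection{Proof of the main results}\label{sec:assembly}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:drift} and Proposition~\ref{prop:repair} give the hypotheses of Theorem~\ref{thm:criterion}. It remains to note that $U(x)^{1/4}\le C(1+\|x\|_{H^1})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lipschitz}]
Let $(\xi,\xi')$ be a coupling of $P_t(x,\cdot)$ and $\mu$ that is optimal for $d$, and put $D=\|\xi-\xi'\|_{H^1}$. Then $D^2\le(1\wedge D)(D+D^2)$. Since $\|\cdot\|_{H^1}^2\le2U$, we have $\E(D+D^2)\le CU(x)$. The Cauchy--Schwarz inequality and \eqref{eq:main} give $\E D\le CU(x)e^{-\beta t/2}$.
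\end{proof}

\appendix

\section{Short-time estimates}

\begin{lemma}\label{lem:short}
Let $M$ be large and $0<\tau\le M^{-3}$. Put
\begin{align*}
 \mathcal B=\{(x,\omega)\in H^1\times\Omega_\tau:\|x\|_{H^1}<2M,\ \|\omega\|_{\Omega_\tau}<2\}.
\end{align*}
For $t\le\tau$ the map $\Phi_t:\mathcal B\to H^1$ is well defined and $C^2$. Its first and second derivatives are bounded independently of $M$ and $\tau$.

Suppose moreover that $\|x\|_{(\varrho)}<2M$ for some $\varrho\in[0,1]$, and that $\Ran Q\subset P_LH$. Let $X$ be the Galerkin solution in \eqref{eq:galerkin} with $X_0=P_Lx$ and driver $\omega$. Then $\Phi_t(x,\omega)$ and $X_t$ have $\|\cdot\|_{(\varrho)}$-norm at most $3M$, and
\begin{align*}
 \|A-A_L\|_{L^2\to H^1}\le CMe^{-\varrho L}.
\end{align*}
\end{lemma}

\begin{proof}
The operators $\mathcal S_t=e^{t(i\partial_x^2-\gamma)}$ are contractions for every norm $\|\cdot\|_{(\varrho)}$. The equation is equivalent to
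\begin{align*}
 u_t=\mathcal S_tx+Z_t-i\int_0^t\mathcal S_{t-s}|u_s|^2u_s\dd s,\qquad
 Z_t=Q\omega_t+\int_0^t\mathcal S_{t-s}(i\partial_x^2-\gamma)Q\omega_s\dd s .
\end{align*}
The term $Z$ is linear in $\omega$, and $\|Z_t\|_{(\varrho)}\le C\|\omega\|_{\Omega_\tau}$. On the ball of radius $3M$, the nonlinear term has norm at most $CM^3\tau\le C$. Its first derivative is bounded by $CM^2\tau\le1/2$, and its second by $CM\tau$. The contraction principle and the implicit function theorem give the assertions on $\Phi_t$. The same argument applies to $X$. It also bounds the tangent flows $J_{s,t}$ and $J^L_{s,t}$ of the two systems by $2$ in the norm $\|\cdot\|_{(\varrho)}$.

We have $\|(I-P_L)f\|_{H^1}\le e^{-\varrho L}\|f\|_{(\varrho)}$. The difference $u-X$ has initial value $(I-P_L)x$. It solves the free damped equation with the source
\begin{align*}
 -i\bigl(|u|^2u-|X|^2X\bigr)-i(I-P_L)|X|^2X .
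\end{align*}
Hence $\|u-X\|_{H^1}\le CMe^{-\varrho L}$ on $[0,\tau]$. For $b=b_j$ and $\psi_t=J^L_{s,t}b$, the difference $J_{s,t}b-\psi_t$ vanishes at $t=s$. It solves the linearized equation with the source
\begin{align*}
 -i(V_u-V_X)\psi-i(I-P_L)V_X\psi ,
\end{align*}
whose $H^1$ norm is at most $CM^2e^{-\varrho L}$. Integrating in time proves the bound on $A-A_L$.
\end{proof}

\section{Quantitative nondegeneracy on a short interval}

We use the Carbery--Wright inequality \cite[Theorem~8]{CW} in the following form. There is an absolute constant $C$ such that every nonzero polynomial $G$ of degree at most $k$ in finitely many independent Gaussian variables satisfies
\begin{align}\label{eq:CW}
 \PP\bigl\{|G|<\varepsilon(\E G^2)^{1/2}\bigr\}\le Ck\,\varepsilon^{1/k},\qquad\varepsilon>0 .
\end{align}
The constant does not depend on the number of variables. So \eqref{eq:CW} extends to continuous polynomials of a Brownian path, by piecewise linear approximation of the path.

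\begin{lemma}\label{lem:cell}
There are $\kappa_0,C_3\ge1$ such that the following holds for large $L$. Let $1\le N\le L^{1/3}$ and $0<\theta\le L^{-\kappa_0}$. Let $(X,p)$ solve \eqref{eq:galerkin} with deterministic data $x,\eta\in P_LH$ such that
\begin{align*}
 \|x\|\le L,\qquad\|\eta\|\le2,\qquad\|P_N\eta\|\ge\theta .
\end{align*}
Then
\begin{align*}
 \PP\Bigl\{\sup_{t\le\theta}|Q^*p_t|\ge\theta^{C_3N}\Bigr\}\ge\frac12 .
\end{align*}
\end{lemma}

\begin{proof}
Take $n$ and $\mathbf e_0,\dots,\mathbf e_n$ from Lemma~\ref{lem:words}. If $n=0$, the conclusion holds already at $t=0$, so assume $n\ge1$. Put $n_*=\lceil C_0N\rceil$ and $K=3n_*$. All partial products in the word \eqref{eq:word} have frequencies at most $CN\le L$. The word is therefore unchanged by the Galerkin truncation. The constants below do not depend on $\theta$ or $\kappa_0$.

\emph{Step 1: Expansion in the length of the interval.}
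For $\omega\in C_0([0,1];\R^m)$ and a parameter $\lambda$, consider the system
\begin{align}\label{eq:lambda}
 X(s)=x+Q\omega(s)+\lambda\int_0^sF_L(X),\qquad
 p(s)=\eta-\lambda\int_0^sDF_L(X)^*p,\qquad s\le1 .
\end{align}
Let $B$ be a standard Brownian motion. By scaling, the value $p_{\sigma^2}$ in \eqref{eq:galerkin} has the law of $p(1)$ for $\lambda=\sigma^2$ and $\omega=\sigma B$.

The vector fields in \eqref{eq:lambda} are real polynomials. They extend to the complexification of the real space $P_LH$, with the bounds \eqref{eq:galerkin-bounds} unchanged up to constants. Suppose $\sup|\omega|\le1$. Then the solution is holomorphic in $|\lambda|<cL^{-3}$, with $\|X\|\le3L$ and $\|p\|\le4$. Write $X=\sum_j\lambda^jX^j$ and $p=\sum_j\lambda^jp^j$. Cauchy's estimates give, for $0\le\lambda\le\theta$ and $\kappa_0\ge4$,
\begin{align}\label{eq:tail}
 \Bigl\|p(1)-\sum_{j\le K}\lambda^jp^j(1)\Bigr\|\le C(CL^3\theta)^{K+1}.
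\end{align}

The coefficients are defined for every $\omega$ by matching powers of $\lambda$, starting from $X^0=x+Q\omega$ and $p^0=\eta$. Since $F_L$ is cubic, $X^j$ and $p^j$ are continuous polynomials in $\omega$ of degrees at most $2j+1$ and $2j$. Denote their homogeneous parts of these degrees by $\widehat X^j$ and $\widehat p^{\,j}$. They obey the same recursion, with $x$ and the linear part of $F_L$ deleted.

\emph{Step 2: Extraction of the word.}
For $1\le l\le n$, let $\chi_l$ be the tent function on $[(l-1)/n,l/n]$ with slopes $\pm\sqrt n$. The paths $\chi_l\mathbf e_l$ are orthonormal in the Cameron--Martin space, and $\int\chi_l^2=(12n^2)^{-1}$. Let $\mathcal D$ be the operator of order $2n$ that differentiates twice in each of these directions. By the degree bound, $\mathcal Dp^j=0$ for $j<n$, and $\mathcal Dp^n=\mathcal D\widehat p^{\,n}$ is constant.

To compute this constant, take $\omega=\sum_lz_l\chi_l\mathbf e_l$. The tents have disjoint interiors, so $\widehat X^1$ is a combination of the monomials $z_l^3$. By induction, every monomial of $\widehat X^j$ with $j\ge1$ is divisible by some $z_l^3$. Such monomials do not contribute to $\prod_lz_l^2$. Modulo them,
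\begin{align*}
 \widehat p^{\,n}(1)=(-1)^n\int_{0<s_1<\dots<s_n<1}
 (P_L\cM_{Q\omega(s_n)})^*\cdots(P_L\cM_{Q\omega(s_1)})^*\eta\,\dd s .
\end{align*}
On the $l$th tent, $\cM_{Q\omega(s)}=z_l^2\chi_l(s)^2\cM_{Q\mathbf e_l}$. The monomial $\prod_lz_l^2$ arises exactly when $s_l$ lies in the $l$th tent for every $l$. Therefore
\begin{align}\label{eq:signal}
 \Theta:=\mathcal D\ip{p^n(1)}{Q\mathbf e_0}
 =(-6n^2)^{-n}\ip\eta{\cM_{Q\mathbf e_1}\cdots\cM_{Q\mathbf e_n}Q\mathbf e_0},
\end{align}
and \eqref{eq:word} gives $|\Theta|\ge\theta L^{-CN}$.

\emph{Step 3: A lower bound in mean square.}
Define
\begin{align*}
 G_\sigma=\sum_{j\le K}\sigma^{2j}\ip{p^j(1;\sigma B)}{Q\mathbf e_0}.
\end{align*}
This is a polynomial of degree at most $2K$ in $B$ and at most $4K$ in $\sigma$. The variables $\xi_l=\int\chi_l'\,\mathbf e_l\cdot\dd B$ are independent standard Gaussians. Gaussian integration by parts and Step 2 give
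\begin{align*}
 \E\Bigl[G_\sigma\prod_{l=1}^n(\xi_l^2-1)\Bigr]
 =\sum_{j=n}^K\sigma^{2j+2n}\,\E\ip{(\mathcal Dp^j)(1;\sigma B)}{Q\mathbf e_0}
 =\sigma^{4n}q(\sigma),
\end{align*}
where $q$ is a polynomial of degree at most $4K$ with $q(0)=\Theta$. Chebyshev's extremal inequality, applied on $[\sqrt\theta/2,\sqrt\theta]$, gives a point $\sigma$ of this interval with $|q(\sigma)|\ge6^{-4K}|\Theta|$. Fix this $\sigma$. The product $\prod_l(\xi_l^2-1)$ has $L^2$ norm $2^{n/2}$, so
\begin{align*}
 (\E G_\sigma^2)^{1/2}\ge2^{-n/2}(\theta/4)^{2n}6^{-4K}|\Theta|\ge\theta^{2n_*+1}L^{-CN}.
\end{align*}

\emph{Step 4: Conclusion.}
Apply \eqref{eq:CW} with $k=2K$ and $\varepsilon=(4Ck)^{-k}$. With probability at least $3/4$,
\begin{align}\label{eq:G-lower}
 |G_\sigma|\ge\theta^{2n_*+1}L^{-C'N}
\end{align}
for a fixed $C'$. Also $\sup|\sigma B|\le1$ with probability at least $3/4$. On the latter event, \eqref{eq:tail} shows that $\ip{p(1)}{Q\mathbf e_0}$ differs from $G_\sigma$ by at most
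\begin{align*}
 \theta^{2n_*+1}\cdot C(CL^3)^{3n_*+1}\theta^{n_*}.
\end{align*}
Since $n_*\ge N$, this is less than half the right side of \eqref{eq:G-lower} once $\kappa_0$ is large enough. Hence
\begin{align*}
 |Q^*p_{\sigma^2}|\ge\tfrac12\theta^{2n_*+1}L^{-C'N}\ge\theta^{C_3N}
\end{align*}
with probability at least $1/2$, for a suitable $C_3$. As $\sigma^2\le\theta$, the lemma is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFZ} Z.~Brze\'zniak, B.~Ferrario and M.~Zanella, Ergodic results for the stochastic nonlinear Schr\"odinger equation with large damping, \emph{J. Evol. Equ.} 23 (2023).

\bibitem{CW} A.~Carbery and J.~Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$, \emph{Math. Res. Lett.} 8 (2001), 233--248.

\bibitem{CXZ} Y.~Chen, S.~Xiang and Z.~Zhang, Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise, arXiv:2604.05911.

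\bibitem{CXZZ} Y.~Chen, S.~Xiang, Z.~Zhang and J.-C.~Zhao, Exponential mixing for the randomly forced NLS equation, preprint, 2025.

\bibitem{DO} A.~Debussche and C.~Odasso, Ergodicity for a weakly damped stochastic non-linear Schr\"odinger equation, \emph{J. Evol. Equ.} 5 (2005), 317--356.

\bibitem{Gh} J.-M.~Ghidaglia, Finite dimensional behavior for weakly damped driven Schr\"odinger equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988), 365--405.

\bibitem{GL} J.~Guo and Z.~Liu, Polynomial mixing for a weakly damped stochastic nonlinear Schr\"odinger equation, \emph{Acta Math. Sci.}

\bibitem{HM06} M.~Hairer and J.~C.~Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006), 993--1032.

\bibitem{HM08} M.~Hairer and J.~C.~Mattingly, Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations, \emph{Ann. Probab.} 36 (2008), 2050--2091.

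\bibitem{HM11} M.~Hairer and J.~C.~Mattingly, A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs, \emph{Electron. J. Probab.} 16 (2011), 658--738.

\bibitem{KT} H.~Koch and D.~Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, \emph{Duke Math. J.} 167 (2018), 3207--3313.

\bibitem{KNS} S.~Kuksin, V.~Nersesyan and A.~Shirikyan, Exponential mixing for a class of dissipative PDEs with bounded degenerate noise, \emph{Geom. Funct. Anal.} 30 (2020), 126--187.

\bibitem{KS} S.~Kuksin and A.~Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

\bibitem{LLL} Q.~Lin, R.~Liu and K.~Lu, Spectral gap for the stochastic primitive equations under degenerate Brownian forcing, arXiv:2610.05814.

\bibitem{LL} R.~Liu and K.~Lu, Spectral gap for the three-dimensional damped cubic wave equation with degenerate noise, arXiv:2608.28459.

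\bibitem{LLS} R.~Liu, K.~Lu and L.~Shi, Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise, arXiv:2609.08645.

\bibitem{Mar} D.~Martirosyan, Exponential mixing for the white-forced damped nonlinear wave equation, \emph{Evol. Equ. Control Theory} 3 (2014), 645--670.

\bibitem{MP} J.~C.~Mattingly and \'E.~Pardoux, Malliavin calculus for the stochastic 2D Navier--Stokes equation, \emph{Comm. Pure Appl. Math.} 59 (2006), 1742--1790.

\bibitem{NP} I.~Nourdin and G.~Poly, Convergence in total variation on Wiener chaos, \emph{Stochastic Process. Appl.} 123 (2013), 651--674.

\bibitem{OT} M.~Oliver and E.~S.~Titi, Analyticity of the attractor and the number of determining nodes for a weakly damped driven nonlinear Schr\"odinger equation, \emph{Indiana Univ. Math. J.} 47 (1998), 49--73.

\bibitem{Sa} A.~Sarychev, Controllability of the cubic Schroedinger equation via a low-dimensional source term, \emph{Math. Control Relat. Fields} 2 (2012), 247--270.

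\bibitem{ZS} V.~E.~Zakharov and A.~B.~Shabat, Interaction between solitons in a stable medium, \emph{Sov. Phys. JETP} 37 (1973), 823--828.

\end{thebibliography}

\end{document}
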